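# Breuil–Mézard identities in K-theory for arbitrary Hodge–Tate weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Breuil–Mézard identities between the crystalline loci of the Emerton–Gee stack for every $p$, every $p$-adic field, every dimension and every Hodge type, including irregular ones. They hold in the Grothendieck group of coherent sheaves, and for regular Hodge types their leading terms are the conjectured identities of cycles. For irregular Hodge types we prove identities of cycles in a bounded range, and show that such identities fail in general.

## 1. Introduction

### Overview

Let $K/\mathbb Q_p$ be finite, with residue field $k$ and ramification degree $e$. Write $\mathcal X_d$ for the Emerton–Gee stack in dimension $d$. A Hodge type $\mu$ consists of integers $\mu_{\kappa,1}\ge\dots\ge\mu_{\kappa,d}$ for each embedding $\kappa$ of $K$. It is *regular at $\kappa$* if these are distinct, and *regular* if this holds for all $\kappa$. Let $\mathcal X_d^\mu$ be the crystalline locus of type $\mu$. The crystalline Breuil–Mézard conjecture [BM, EG] asks for cycles $\mathcal C_\lambda$, indexed by the irreducible mod $p$ representations of $\mathrm{GL}_d(k)$, such that
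$$[\overline{\mathcal X}{}^\mu_d]=\sum_\lambda m(\lambda,\mu)\,\mathcal C_\lambda\tag{1.1}$$
for every regular $\mu$. Here $m(\lambda,\mu)$ is the multiplicity of $\lambda$ in the reduction of $\bigotimes_\kappa H^0(\mu_\kappa-\rho)$, and $\rho=(d-1,\dots,0)$.

Bartlett [B1] proved (1.1) for $d=2$, $p>2$ and $\sum_{\kappa|_k=\kappa_0}(\mu_{\kappa,1}-\mu_{\kappa,d})\le p$ for all $\kappa_0$. He later obtained one inequality for reductive groups [B2]. Pham and Yin [PY] proved the equality for reductive groups under the bound $p+e-1$, strict for one $\kappa_0$. Other known cases, which also allow inertial types, are:

1. $d=2$ and $K=\mathbb Q_p$, starting with [K3].
2. Minimal regular weight, for $d=2$, $p>2$ [GK] and for $d=3$, $p\ge5$ [BLL].
3. Unramified $K$, with tame types that are generic relative to $\mu$ [LLLM, FL].

All of these concern regular weights and top dimensional cycles. Irregular loci have smaller dimension; inclusions among them in small weight are studied in [B+, KLS]. We remove all four hypotheses of Bartlett's theorem, including regularity, and lift the identities from cycles to sheaves.

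### Main result

The generic fibre of $\mathcal X^\mu_d$ carries filtered bundles $D_\kappa$, the components of $D_{\rm dR}$. Let $\nu=(\nu_\kappa)$ with $\nu_\kappa\in\mathbb Z^d$. On the space of complete flags $\mathcal F_{\kappa,\bullet}$ refining these filtrations, consider the line bundle
$$\bigotimes_{\kappa,j}(\mathcal F_{\kappa,j}/\mathcal F_{\kappa,j-1})^{\otimes(\nu_{\kappa,j}-j+1)}.$$
Its derived pushforward specialises to a class $\langle\mu,\nu\rangle$ in the Grothendieck group $G_0(\mathcal X_{d,\rm red})$ of coherent sheaves. If every $\nu_\kappa$ equals $\nu^0=(0,1,\dots,d-1)$, this is the structure sheaf of $\overline{\mathcal X}{}^\mu_d$.

Take variables $x_{\kappa_0,i},y_{\kappa_0,i}$, for $\kappa_0$ an embedding of $k$ and $1\le i\le d$. Set
$$a(\mu,\nu)=\prod_\kappa\det\big(x_{\kappa|_k,i}^{\mu_{\kappa,j}}\,y_{\kappa|_k,i}^{\nu_{\kappa,j}}\big)_{i,j}.$$
The $\mathbb Z$-span $\mathcal A$ of these products is a module over the ring $\mathcal S$ of integral Laurent polynomials that are, for each $\kappa_0$, symmetric in the pairs $(x_{\kappa_0,i},y_{\kappa_0,i})$. Define an endomorphism $\mathrm{Fr}$ of $\mathcal S$ by $x_{\kappa_0\circ\varphi,i}\mapsto x_{\kappa_0,i}^p$ and $y_{\kappa_0\circ\varphi,i}\mapsto y_{\kappa_0,i}$.

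**Theorem 1.2.** *For all $p$, $K$ and $d$ there is a homomorphism $\mathcal A\to G_0(\mathcal X_{d,\rm red})$ sending $a(\mu,\nu)$ to $\langle\mu,\nu\rangle$ for every Hodge type $\mu$ and every $\nu$. It kills $(\mathrm{Fr}(s)-s)\mathcal A$ for every $s\in\mathcal S$.*

To put this in the shape of (1.1), let $\mu$ be regular on a nonempty set $J$ of embeddings. Let $m_J(\lambda,\mu)$ be the multiplicity of $\lambda$ in the reduction of $\bigotimes_{\kappa\in J}H^0(\mu_\kappa-\rho)$. Write $\langle\mu\rangle_J=\langle\mu,\nu\rangle$, where $\nu_\kappa=0$ on $J$ and $\nu_\kappa=\nu^0$ elsewhere. This is the specialisation of a line bundle, so its leading term is $[\overline{\mathcal X}{}^\mu_d]$.

**Theorem 1.3.** *Fix $J$ and arbitrary weights $\mu_\kappa$ for $\kappa\notin J$. There are classes $\mathcal C_\lambda\in G_0(\mathcal X_{d,\rm red})$ such that*
$$\langle\mu\rangle_J=\sum_\lambda m_J(\lambda,\mu)\,\mathcal C_\lambda$$
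*for all choices of regular $\mu_\kappa$, $\kappa\in J$. When $J$ contains every embedding, taking leading terms gives (1.1) for all regular $\mu$.*

For regular weights, identities of this kind are expected from the categorical conjectures of [EGH]. When $d=2$ each $\lambda$ is the reduction attached to a regular Hodge type $\widetilde\lambda$. The cycles in (1.1) are then the $[\overline{\mathcal X}{}^{\widetilde\lambda}_2]$, as in [B1].

For irregular weights, an identity in $G_0(\mathcal X_{d,\rm red})$ need not give one of cycles. It does so in small weight.

**Theorem 1.4.** *Suppose that $\mu$ is regular on $J$ and zero outside $J$, and that for each $\kappa_0$*
$$\sum_{\kappa\in J,\ \kappa|_k=\kappa_0}(\mu_{\kappa,1}-\mu_{\kappa,d}-1)\le p-1.$$
*Decompose $\bigotimes_{\kappa\in J}H^0(\mu_\kappa-\rho)=\bigoplus H^0(\lambda)^{\oplus m_\lambda}$ as a representation of $\prod_{\kappa_0}\mathrm{GL}_d$ in characteristic zero. Then, as cycles,*
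$$[\overline{\mathcal X}{}^\mu_d]=\sum_\lambda m_\lambda[\overline{\mathcal X}{}^{\widetilde\lambda}_d].$$
*Here $\widetilde\lambda_\kappa$ is $\lambda_{\kappa_0}+\rho$ for one chosen $\kappa\in J$ above each $\kappa_0$ in the image of $J$, is $\rho$ on the rest of $J$, and is zero outside $J$.*

For $d=2$ every Hodge type is a twist of one which is regular on some $J$ and zero outside it. In large weight the passage to $G_0$ is necessary.

**Proposition 1.5.** *Let $p\ge5$, $K=\mathbb Q_{p^2}$, $d=2$ and $J=\{\kappa\}$. There are no cycles $\mathcal C_\lambda$ with $[\overline{\mathcal X}{}^\mu_2]=\sum m_J(\lambda,\mu)\mathcal C_\lambda$ for all $\mu$ regular on $J$ and zero outside $J$.*

We do not treat nontrivial inertial types, or the effectivity of the cycles in (1.1) for $d>2$. We also do not claim that the bound in Theorem 1.4 is optimal.

### Method

*Part 1: A local model with variable monodromy.* A prismatic crystal over $\mathcal O_K$ turns out to be described by one matrix, subject only to a nilpotence condition. We consider the space $H$ of such matrices together with a stable lattice. Its special fibre is paved by affine spaces for every bound on the lattice, so torus localisation detects identities in its K-theory.

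Localisation was introduced into this subject by Feng and Le Hung [FL] and is used in [PY]. A variable truncated monodromy operator appears in [BLL]. Our paving, and the generators in Lemma 9.1, are modelled on the Coulomb branch constructions of [BFN].

*Part 2: From the local model to Galois representations.* The moduli of $F$-crystals is cut out, in a space smooth over $H$, by a section of a vector bundle. The Koszul complex of this section carries identities from $H$ to $\mathcal X_d$. We only need to understand it in characteristic zero.

*Part 3: The Frobenius relation.* We also modify lattices along $\varphi(E(u))$. On $H$ this multiplies characters by $\mathrm{Fr}(s)$. On $F$-crystals the modification descends through $\varphi$ and changes the Hodge type, which multiplies characters by $s$.

## 2. Notation

**2.1.** Fix a uniformiser $\pi$ of $K$, with minimal polynomial $E=E(u)$ over $W(k)$, and a compatible system of $p$-power roots of $\pi$. Let $L/\mathbb Q_p$ be finite, containing a Galois closure of $K$ and all $p^2$-th roots of each $\kappa(\pi)$. Write $\mathcal O,\varpi,\mathbb F$ for its integers, uniformiser and residue field. A bar denotes reduction modulo $\varpi$.

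Coefficient rings $A$ are $p$-adically complete $\mathcal O$-algebras, topologically of finite type. Put $\mathfrak S=W(k)[[u]]$ and
$$\mathfrak S_A=(W(k)\otimes_{\mathbb Z_p} A)[[u]]=\prod_{\kappa_0}A[[u]],\qquad \mathfrak m=(\varpi,u).$$
The Frobenius $\varphi$ is $A$-linear, with $\varphi(u)=u^p$. We have $E=\prod E_\kappa$, where $E_\kappa$ is $u-\kappa(\pi)$ in the factor $\kappa|_k$ and $1$ elsewhere. The element $\varphi(E_\kappa)$ is $u^p-\kappa(\pi)$ in the factor $\kappa_0$ with $\kappa_0\circ\varphi=\kappa|_k$.

**2.2.** Let $\mathrm{Fl}_\mu$ classify tuples, indexed by $\kappa$, of decreasing filtrations on $L^d$ with jumps $\mu_\kappa$. We use the following facts.

- The stack $\mathcal X_{d,\rm red}$ is of finite type and of dimension $[K:\mathbb Q_p]d(d-1)/2$ [EG, 6.5.1].
- The closed substack $\mathcal X_d^\mu$ is a flat $p$-adic formal algebraic stack of finite type. Its special fibre is equidimensional of dimension $\dim\mathrm{Fl}_\mu$ [EG, §4.8].
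- Its generic fibre is smooth of the same dimension [K2, 3.3.8].

**2.3.** Let $G=\prod_{\kappa_0}\mathrm{GL}_d\subset\widetilde G=\prod_\kappa\mathrm{GL}_d$. Let $T\subset G$ be the diagonal torus, with characters $y_{\kappa_0,i}$. Write $\mathcal K$ for the direct sum over $\mu$ of the Grothendieck groups of $\widetilde G$-equivariant bundles on $\mathrm{Fl}_\mu$. It has a basis consisting of tensor products of Schur functors of the graded pieces.

A $T$-fixed point $z\in \mathrm{Fl}_\mu$ is a tuple of coordinate filtrations. Let $\xi(z)_{\kappa_0,j}$ be the sum, over the $\kappa$ above $\kappa_0$, of the degrees of the $j$-th basis vector. With $\wedge_{-1}=\sum(-1)^n\wedge^n$, define on $\mathcal K$
$$\mathrm{ch}(\mathcal V)=\sum_z\frac{\mathcal V_z}{\wedge_{-1}\Omega_z}\,x^{\xi(z)}\in\mathbb Q(y)[x^{\pm1}].$$
Let $\mathcal V(\mu,\nu)\in\mathcal K$ be the derived pushforward of the line bundle from the introduction. The cotangent weights at the standard complete flag are $y_i/y_j$ for $i<j$. Localisation therefore gives
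$$\mathrm{ch}\,\mathcal V(\mu,\nu)=a(\mu,\nu)/\Delta,\qquad\Delta=\prod_\kappa\prod_{i<j}(y_{\kappa|_k,j}-y_{\kappa|_k,i}).\tag{2.4}$$

## 3. Cycles

**3.1.** Let $\mathcal Z$ be a $p$-adic formal algebraic stack of finite type over $\mathcal O$. Statements about its generic fibre $\mathcal Z_\eta$ refer to the rigid generic fibres of smooth charts. If $R$ is a finite local $L$-algebra, then $\mathcal Z_\eta(R)=\varinjlim\mathcal Z(A)$, where $A$ runs over the orders in $R$. A proper morphism of rigid spaces which is bijective on all such points is an isomorphism.

**3.2.** For a coherent sheaf $\mathcal G$ on $\mathcal Z$, put
$$\mathrm{sp}(\mathcal G)=[\mathcal G/\varpi]-[\mathcal G[\varpi]]\in G_0(\overline{\mathcal Z})=G_0(\mathcal Z_{\rm red}).$$
This is additive and kills torsion sheaves, so it depends only on $\mathcal G_\eta$. It is a derived restriction. Hence it commutes with smooth pullback, with representable proper pushforward, and with tensoring by Koszul complexes.

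Suppose that $\mathcal Z$ is flat and $\mathcal G_\eta$ is a line bundle. Localise a chart at a generic point of its special fibre. There $\mathcal G$ is isogenous to the structure sheaf. So the generic lengths of $\mathrm{sp}(\mathcal G)$ give the cycle $[\overline{\mathcal Z}]$.

**3.3.** We use Thomason's results on equivariant K-theory [T1, T2]. Pullback along a torsor under a vector bundle is bijective on $G_0$. Restriction $G_0^G\to G_0^T$ is injective. Pushforward from the $T$-fixed locus is bijective after tensoring with $\mathbb Q(y)$.

## 4. Crystals

**4.1.** Let $\mathfrak S^1=W(k)[[u,v]]\{X\}^\wedge$, with $X=(v-u)/E(u)$, be the self-product of the Breuil–Kisin prism. Its structure maps $p_1,p_2$ send $u$ to $u$ and $v$. We regard it as an $\mathfrak S$-module through $p_1$. The kernel $\mathfrak a$ of the diagonal $\mathfrak S^1\to\mathfrak S$ is topologically generated by the $\delta^n(X)$. Put $\gamma=E'(\pi)$. By [MW, §2]:

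- $\mathfrak S^1$ is completely flat over $\mathfrak S$, and $\varphi(\mathfrak a)\subset E\mathfrak S^1$.
- $\mathfrak S^1/E$ is the completed divided power algebra on $X$ over $\mathcal O_K$.
- Modulo $E$, the unit $E(v)/E(u)$ is $1+\gamma X$ and the composition law is $X_1+X_2+\gamma X_1X_2$.

Choose lifts $b_n$ of $X^n/n!$, with $b_n=X^n/n!$ for $n<p$ and $b_n\in\mathfrak a$ for $n>0$. They form a topological basis of $\mathfrak S^1$.

**4.2.** A *crystal* over $A$ is a finite $\mathfrak S_A$-module $M$ with a descent datum over $\mathfrak S^1\widehat\otimes A$. We write this as a $p_2$-semilinear map $m\mapsto\sum\theta_n(m)\otimes b_n$, and put $\theta=\theta_1$. Subcrystals are also called *stable* submodules.

The ideals $\mathfrak m$, $(E_\kappa)$, $(\varphi(E_\kappa))$ and their products are stable. The principal ones are invertible crystals, so we can speak of stable lattices in $M[1/E\varphi(E)]$.

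The dual $\mathcal D=\mathrm{Hom}_{\mathfrak S}(\mathfrak S^1,\mathfrak S)=\prod_n\mathfrak S\theta_n$ is a profinite ring under convolution, and $E\mathcal D=\mathcal DE$. The composition law gives
$$\theta_n\equiv\prod_{i=0}^{n-1}(\theta-i\gamma)\pmod E.$$
So $\mathcal D/E$ is the completion of $\mathcal O_K[\theta]$ along $(\pi,\theta^p-\gamma^{p-1}\theta)$. It follows that $\mathcal D$ is Noetherian, that powers of the preimage of this ideal define its topology, and that $\mathfrak S$ and $\theta$ generate a dense subring.

Put $\mathcal D_A=\mathcal D\widehat\otimes A=\prod\mathfrak S_A\theta_n$. By duality, crystals are the $\mathcal D_A$-modules $M$, finite over $\mathfrak S_A$, for which $\theta^p-\gamma^{p-1}\theta$ is nilpotent on $M/\mathfrak mM$. A submodule is stable as soon as $\theta$ preserves it.

**Proposition 4.3.** *Let $I\subset\mathfrak S_A$ be a stable ideal and let $M=(\mathfrak S_A/I)^d$, with basis $(e_j)$.*

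1. *The formula $\theta(e_j)=\sum_i\Theta_{ij}e_i$ gives a bijection between crystal structures on $M$ and matrices $\Theta$ for which $\Theta^p-\gamma^{p-1}\Theta$ is nilpotent modulo $\mathfrak m$.*
2. *For a crystal $N$ killed by $I$, the groups $\mathrm{Ext}^*_{\mathcal D_A/I}(M,N)$ are computed by the complex $N^d\to N^d$, $n\mapsto\theta(n)-n\Theta$.*

*Proof.* Put $\mathfrak S'=\mathfrak S_A/I$ and $\mathcal D'=\mathcal D_A/I$. Given $\Theta$, consider the $\mathfrak S'$-linear map
$$\mathcal D'^d\oplus\mathfrak S'^d\to\mathcal D'^d,\qquad((D_j),m)\mapsto m+\sum_jD_j\Big(\theta e_j-\sum_i\Theta_{ij}e_i\Big).$$
Both sides are products of copies of the Noetherian ring $\mathfrak S'$, hence flat and $\mathfrak m$-adically complete. Modulo $\mathfrak m$, the map expresses division with remainder by $\theta-\Theta$ in a completion of $(\mathfrak S'/\mathfrak m)[\theta]$. The nilpotence condition makes this bijective, so the map itself is bijective.

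We obtain a resolution $0\to\mathcal D'^d\to\mathcal D'^d\to M\to0$, which makes $M$ a crystal with matrix $\Theta$. The identity of $M$ is a morphism from this crystal to any other with the same matrix. This proves (1), and the resolution gives (2). ∎

In particular, two crystal structures agree modulo a stable ideal exactly when their matrices do. Write $F(\Theta)$ for the matrix of $\varphi^*M$ in the basis $\varphi^*e_j$. By 4.1, it is divisible by $E$.

**4.4.** Each $\sigma\in G_K$ gives a map $\mathfrak S^1\to A_{\rm inf}$ with $(u,v)\mapsto([\pi^\flat],\sigma[\pi^\flat])$. A crystal thus gives a continuous semilinear $G_K$-action on $M\otimes A_{{\rm inf},A}$.

Fix $\sigma$ moving $\pi^{1/p}$, and write $\sigma(u)=[\varepsilon]u$. The element $t=X(\sigma)$ generates the closed ideal $(u[\varepsilon^{1/p}]-u)$. This ideal is $\delta$-stable, since its generator is a difference of Teichmüller lifts. Hence $b_n(\sigma)=c_nt$ for $n\geq1$.

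In $A_{\rm inf}/E$, the element $t$ is a unit multiple of $\pi(\zeta_p-1)$, and $c_n=t^{n-1}/n!$. So $c_n\in(p,u)$ for $n\ge2$. If $M$ is free and $\theta_n$ has matrix $\Theta_n$, then $(\sigma-1)/t$ has matrix
$$\nabla=\Theta+\sum_{n\ge2}c_n\Theta_n.\tag{4.5}$$

**Lemma 4.6.** *Let $A$ be an $\mathbb F$-algebra. If $\Theta\equiv\Theta'$ modulo $u^n$ in the factor $\kappa_0\circ\varphi$, then $F(\Theta)\equiv F(\Theta')$ modulo $u^{pn+e+p-1}$ in the factor $\kappa_0$.*

*Proof.* Proposition 4.3, (4.5) and induction on $n$ show that $\Theta\equiv\Theta'$ modulo $u^n$ if and only if $\nabla\equiv\nabla'$ modulo $u^n$. Frobenius pullback replaces $\nabla$ by $t^{p-1}\varphi(\nabla)$. Modulo $p$, the element $t^{p-1}$ is a unit multiple of $u^{e+p-1}$. ∎

In the next two lemmas $p$ is inverted.

**Lemma 4.7.** *Let $\mathfrak N$ be a free crystal with $\theta\mathfrak N\subset E\mathfrak N$. Stable lattices $\Lambda$ which equal $\mathfrak N$ away from $E_\kappa$ correspond bijectively to filtrations on $D_\kappa=\mathfrak N/E_\kappa$, by*
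$$\mathrm{Fil}^n=\text{the image of }\mathfrak N\cap E_\kappa^n\Lambda.$$
*Moreover $\Lambda/E_\kappa\Lambda=\bigoplus\mathrm{gr}^n$, with $\theta$ acting on $\mathrm{gr}^n$ by $-n\kappa(\gamma)$.*

*Proof.* Put $z=E_\kappa$. On $z^j\mathfrak N/z^{j+1}\mathfrak N$, the operator $\theta$ is the scalar $j\kappa(\gamma)$. So its kernel on $\mathfrak N/z^{2r}$ maps isomorphically to $D_\kappa$. By Proposition 4.3(2), this trivialises the crystal $\mathfrak N/z^{2r}$.

The eigenspaces of $\theta$ on $z^{-r}\mathfrak N/z^r\mathfrak N$ are therefore $D_\kappa z_j$, for scalars $z_j\equiv z^j$ modulo $z^{j+1}$. A stable lattice has the form $\bigoplus\Lambda_jz_j$ for direct summands $\Lambda_j\subset D_\kappa$. Stability under $z$ forces $\Lambda_j\subset\Lambda_{j+1}$, so the lattice is generated by the $z^j\Lambda_j$. Conversely, every such lattice is stable. Taking $\mathrm{Fil}^n=\Lambda_{-n}$ proves both assertions. ∎

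Call a crystal *split* if it is killed by $E_\kappa$ and $\theta$ is diagonalisable with eigenvalues in $\kappa(\gamma)\mathbb Z$.

**Lemma 4.8.** *Let $M,M'$ be split crystals with coefficients in a finite $L$-algebra.*

1. *Every subcrystal of $\varphi^*M$ is $\varphi^*S_0$ for a unique subcrystal $S_0\subset M$.*
2. *If the coefficients form a field, then $\varphi^*$ induces an isomorphism*
$$\mathrm{Ext}^1_{\mathcal D_A/E_\kappa}(M,M')\cong\mathrm{Ext}^1_{\mathcal D_A/\varphi(E_\kappa)}(\varphi^*M,\varphi^*M').$$

*Proof.* Let $C$ be the completed algebraic closure of $K$, and let $M_n$ be the $n\kappa(\gamma)$-eigenspace. We have $\varphi^*M=M\otimes_KK(\pi^{1/p})$. Extending scalars to $A_{\rm inf}[1/p]/\varphi(E)\cong C$ gives the semilinear representation $\bigoplus M_n\otimes_KC(n)$. By Tate's theorem [Ta], its stable subspaces have the form $\bigoplus S_n\otimes_KC(n)$. This proves (1). Applying (1) to graphs shows that $\varphi^*$ is bijective on Hom.

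By Proposition 4.3(2), Hom and $\mathrm{Ext}^1$ have the same dimension on each side. It therefore suffices to prove injectivity in (2). The source is $\bigoplus\mathrm{Hom}(M_n,M'_n)$, and an element $h$ gives the Galois cocycle $\sigma\mapsto\gamma^{-1}\log(\sigma(E)/E)\,h$. Since $E$ generates $\mathrm{gr}^1B_{\rm dR}=C(1)$, the cocycle $\log(\sigma(E)/E)$ is cohomologous to $\log\chi_{\rm cyc}$. This is nonzero in $H^1(G_K,C)$ by [Ta]. ∎

## 5. Local models

**5.1.** Fix $h\ge1$, and put $P=(E\varphi(E))^h$ and $\mathfrak N=\mathfrak S_A^d$. Let $\mathrm{Gr}$ be the projective formal scheme of lattices $P\mathfrak N\subset\Lambda\subset P^{-1}\mathfrak N$. Let $B$ be the formal affine space of matrices $\Xi$ over $\mathfrak S_A/P^5$ which are divisible by $E$.

By Proposition 4.3, $B$ classifies the crystal structures on $\mathfrak N/P^5$ that are trivial modulo $E$. Define the closed formal subscheme
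$$H=\{(\Xi,\Lambda):\Lambda\text{ is stable}\}\subset B\times\mathrm{Gr}.$$
The group $\mathrm{GL}_d(\mathfrak S_A)$ acts on $H$ by change of basis. Its subgroup $G$ acts on $B$ by conjugation.

The $T$-fixed points of $\overline{\mathrm{Gr}}$ are the lattices $\Lambda_\xi=\bigoplus u^{-\xi_j}\mathfrak S_{\mathbb F}e_j$. Push forward to $\overline B\times\overline{\mathrm{Gr}}$, apply homotopy invariance and localisation, and write $x^\xi$ for the class of $\Lambda_\xi$. This defines
$$\mathrm{loc}:G_0^G(\overline H)\to\mathbb Q(y)[x^{\pm1}].$$

Theorem 1.4 needs a variant with supports. Let $c=(c_{\kappa_0})$ and $r=(r_{\kappa_0})$, with $0\le c_{\kappa_0}<e$. Let $\overline H{}^{c,r}$ be the closed locus where $\theta\Lambda\subset u^c\Lambda$ and, in each factor, the exponents of the elementary divisors of $\Lambda$ differ by at most $r_{\kappa_0}$. For $c=0$ and $r$ large, this is all of $\overline H$.

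**Lemma 5.2.** *The lattice $\Lambda_\xi$ satisfies $\theta\Lambda_\xi\subset u^c\Lambda_\xi$ if and only if the linear map $\Xi$ satisfies $\Xi\Lambda_\xi\subset u^c\Lambda_\xi$.*

*Proof.* Lift $\Xi$ to $\mathfrak S_A$, work in one factor, and first take $c=0$. Put $O=\mathrm{End}(\mathfrak N)\cap\mathrm{End}(\Lambda_\xi)$. If $\Lambda_\xi$ is stable, so is $Oe_j=\mathfrak N\cap u^{\xi_j}\Lambda_\xi$. Hence $\Xi\in O$.

Conversely, let $\Xi\in O$. We show by induction on $n$ that all $L_{j,n}=Oe_j+u^n\mathfrak N$ are stable; the case $n=0$ is clear. The $O$-module $L_{j,n+1}$ is topologically spanned over $A$ by elements $u^le_i$. If $l=0$, then $\theta(e_i)\in Oe_i\subset L_{j,n+1}$. If $l>0$, then
$$\theta(u^le_i)\in u^l\mathcal D_Ae_i\subset u^lL_{i,n}\subset L_{j,n+1}.$$
So each $Oe_j$ is stable, and hence so is $\Lambda_\xi=\sum u^{-\xi_j}Oe_j$.

For general $c$, note that $v/u=1+u^{e-1}X$ modulo $p$. When $\Lambda_\xi$ is stable, this gives $\theta(u^{-\xi_j}e_j)\equiv u^{-\xi_j}\theta(e_j)$ modulo $u^{e-1}\Lambda_\xi$. Since $\theta$ is linear modulo $u^e$, the lemma follows. ∎

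**Proposition 5.3.** *The map $\mathrm{loc}$ is injective on $G_0^G(\overline H{}^{c,r})$.*

*Proof.* It suffices to treat $G_0^T$. The Iwahori orbit of $\Lambda_\xi$ is an affine space, and it lifts $T$-equivariantly to the group as a product of affine root subgroups. Its preimage in $\overline H{}^{c,r}$ is therefore its product with the fibre over $\Lambda_\xi$. By Lemma 5.2, this fibre is a linear space containing $\overline B{}^T$. So $G_0^T(\overline H{}^{c,r})$ is generated over $\mathbb Z[y^{\pm1}]$ by one element for each $\xi$.

The fixed locus is $\bigsqcup_\xi\overline B{}^T\times\{\Lambda_\xi\}$. By localisation, the rank of the module equals the number of these generators, so the module is free. Finally, the classes of the fixed components map to nonzero multiples of the distinct monomials $x^\xi$. ∎

**5.4.** Fix $\mu$ with $|\mu_{\kappa,j}|<h$ for all $\kappa,j$. Also fix one embedding $\kappa$ and an integer $0\le i\le d$. Let $H^{\mu,i}_\eta\subset H_\eta$ be the closed subspace on which:

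- along $E$, the filtrations attached to $\Lambda$ by Lemma 4.7 have type $\mu$;
- along $\varphi(E_\kappa)$, the lattice $\varphi(E_\kappa)\Lambda$ is the preimage of a submodule $S\subset N:=\mathfrak N/\varphi(E_\kappa)$, of rank $i$ at each of the $p$ zeros;
- elsewhere, $\Lambda=\mathfrak N$.

Put $Q=N/S$. By Lemma 4.7, this space is the product of $\mathrm{Fl}_\mu$ with the space of pairs $(\Xi,S)$ for which $S$ is stable. In particular, $H_\eta^{\mu,0}=B_\eta\times\mathrm{Fl}_\mu$.

**Lemma 5.5.** *Consider a point of $H_\eta^{\mu,i}$ at which, integrally, $N=\varphi^*M$, with $M$ free over $\mathfrak S_A/E_\kappa$ and $M[1/p]$ split. At this point $H^{\mu,i}_\eta$ is smooth of dimension $\dim B+\dim\mathrm{Fl}_\mu$.*

*Proof.* Here $A$ is a discrete valuation ring. Lemma 4.8 gives $S=\varphi^*S_0$, and $S_0\cap M$ is a direct summand of $M$. So $S$ lies in the open subspace of $\mathrm{Grass}(i,d)^p$ coming from integral direct summands of $N$. This subspace is smooth of dimension $p\,i(d-i)$.

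Locally on it, an integral change of basis moves $S$ to the span of $e_1,\dots,e_i$. By Proposition 4.3, stability then means that one block of $\Xi$ vanishes modulo $\varphi(E_\kappa)$. These are $p\,i(d-i)$ independent linear conditions on $B_\eta$. ∎

**5.6.** Let $\mathcal U$ be a representation of $\mathrm{GL}_i\times\mathrm{GL}_{d-i}$ with character $\chi$. In the variables indexed by $\kappa|_k$, put
$$s=\sum_{|I|=i}\chi(y_I,y_{I^c})\prod_{j\in I}x_j\in\mathcal S.$$
We call such elements *elementary*. Applying $\mathcal U$ to the fibres of $S$ and $Q$ at a fixed zero of $\varphi(E_\kappa)$ gives a bundle $\mathcal U(S,Q)$ on $H_\eta^{\mu,i}$. For an irreducible equivariant bundle $\mathcal V$ on $\mathrm{Fl}_\mu$, define
$$\mathbf c(\mathcal V,s)=\mathrm{sp}\big(\mathcal V\otimes\mathcal U(S,Q)\big)\in G_0^G(\overline H),$$
and extend linearly in $\mathcal V$. Equivariant coherent models exist because these bundles are built from subquotients of the universal lattices. For $i=0$ and trivial $\mathcal U$ we write $\mathbf c(\mathcal V)$.

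**Proposition 5.7.** *We have $\mathrm{loc}\,\mathbf c(\mathcal V,s)=\mathrm{Fr}(s)\,\mathrm{ch}(\mathcal V)$.*

*Proof.* The homotopy isomorphism is inverted by derived restriction to any $T$-fixed point of $B$. Take the diagonal matrix $\Xi_0$ of the crystal $\varphi^*\big(\bigoplus_{j=1}^dE^j\mathfrak S_{\mathcal O}\big)$.

By Lemma 4.8, the fibre of $H_\eta^{\mu,i}$ over $\Xi_0$ is, as a rigid space, one copy of $\mathrm{Fl}_\mu$ for each subset $I$ of size $i$. Together with Lemma 5.5, this shows that $H_\eta^{\mu,i}\to B_\eta$ is smooth along the fibre. So derived and ordinary restriction agree.

Now localise on the generic fibre of $\mathrm{Gr}$ and specialise. Let $\kappa_0\circ\varphi=\kappa|_k$. The fixed point $(z,I)$ specialises to $x^{\xi(z)}\prod_{j\in I}x_{\kappa_0,j}^p$, and the fibre of $\mathcal U(S,Q)$ there has character $\chi(y_{\kappa_0,I},y_{\kappa_0,I^c})$. Summing gives the formula. ∎

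## 6. Breuil–Kisin modules

**6.1.** Let $Z$ classify rank $d$ projective $\mathfrak S_A$-modules $\mathfrak M$ with an identification $\varphi^*\mathfrak M[1/P]=\mathfrak M[1/P]$ such that
$$P\varphi^*\mathfrak M\subset\mathfrak M\subset P^{-1}\varphi^*\mathfrak M.$$
Modulo each power of $\varpi$, this is a quotient stack of finite type. It is representable and proper over the stack $\mathcal R$ of étale $\varphi$-modules. These statements follow from [PR, §2] and [EG2, §5.4], after multiplying the Frobenius by $P$.

Let $\widetilde Z$ classify in addition a basis of $\mathfrak M$, taken modulo $P^5\varphi^*\mathfrak M$. For a basis $\beta$, define $g$ by $\beta=\varphi^*(\beta)g$.

Put $m=\deg P$, and let $\mathrm{quo}_l$ denote the quotient in Weierstrass division by $P^l$. In each factor, $P$ and $\varphi(P)$ are products of polynomials $u-z$ with $z\in\varpi\mathcal O$. Hence
$$\mathrm{quo}_l\big(\varphi(P)^{l-2}\mathfrak m^n\big)\subset\mathfrak m^{n+(p(l-2)-l)m}\subset\mathfrak m^{n+1}\qquad(l\ge5).\tag{6.2}$$
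The next lemma is a variant of the contraction argument in [PR].

**Lemma 6.3.** *Each class of bases modulo $P^5\varphi^*\mathfrak M$ contains a unique basis for which $Pg$ is polynomial of degree $<6m$.*

*Proof.* The bases in the class of $\beta$ are the $\beta b$, with $b=1+P^5g^{-1}w$ and $w\in\mathrm{Mat}_d(\mathfrak S_A)$. The matrix of $\beta b$ is $\varphi(b)^{-1}(g+P^5w)$. So the condition reads
$$w=-\mathrm{quo}_6(Pg)-\mathrm{quo}_6\big((\varphi(b)^{-1}-1)(Pg+P^6w)\big).$$
By (6.2), the right side is an $\mathfrak m$-adic contraction in $w$. ∎

**6.4.** The lemma identifies $\widetilde Z$ with the formal scheme of lattices $\Lambda\in\mathrm{Gr}$ equipped with a basis modulo $P^5\mathfrak N$. We obtain a diagram
$$Z\longleftarrow\widetilde Z\longrightarrow\mathrm{Gr}$$
of smooth maps with the same locally constant relative dimension $n_0$.

Let $G$ act through constant changes of the basis $\varphi^*\beta$. The right map is then equivariant. Modulo $\varpi$, the map $[\widetilde Z/G]\to Z$ classifies $k\otimes A$-linear sections of $\mathfrak M/P^5\varphi^*\mathfrak M\to\mathfrak M/u$. It is therefore a torsor under a vector bundle.

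## 7. Crystalline Breuil–Kisin modules

Let $Y$ classify $\mathfrak M\in Z$ together with a crystal structure compatible with Frobenius. Put $\widetilde Y=Y\times_Z\widetilde Z$ and $\widetilde H=H\times_{\mathrm{Gr}}\widetilde Z$.

**Proposition 7.1.** *There is a $G$-equivariant morphism $\omega:\widetilde H\to B$ whose zero locus is $\widetilde Y$.*

*Proof.* Take $(\Xi,g)\in\widetilde H(A)$, and represent $\Xi$ by a polynomial matrix of degree $<5m$. For each $w$, the matrix $\Xi+P^5w$ defines a crystal structure on $\mathfrak N$ which preserves $g\mathfrak N$. Let $\Theta(w)$ be the matrix of $g\mathfrak N$ in the basis $g$. A point of $\widetilde Y$ is the same as a triple $(\Xi,g,w)$ with
$$\Xi+P^5w=F(\Theta(w)).$$

Suppose $w\equiv w'$ modulo $\mathfrak m^n$. By Proposition 4.3, the two descent data on $\mathfrak N$ agree modulo $P^5\mathfrak m^n$. Changing basis multiplies them by $p_1(g)^{-1}$ and $p_2(g)$, so the descent data on $g\mathfrak N$ agree modulo $P^3\mathfrak m^n$. Their Frobenius pullbacks agree modulo $\varphi(P)^3\mathfrak m^n$.

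By (6.2), the equation $w=\mathrm{quo}_5F(\Theta(w))$ therefore has a unique solution. It is functorial in $A$ and equivariant. For this $w$, set $\omega=\Xi-F(\Theta(w))$ modulo $P^5$. ∎

In particular, $Y\to Z$ is affine and of finite type modulo each power of $\varpi$. The Galois action of 4.4 makes $\mathfrak M\otimes W(C^\flat)_A$ an étale $(\varphi,G_K)$-module. By [EG, §2.7], this defines a morphism $Y\to\mathcal X_d$.

**Proposition 7.2.** *The morphism $Y\to\mathcal X_d$ is representable and proper.*

*Proof.* It suffices to show that $Y\to Z\times_{\mathcal R}\mathcal X_d$ is a closed immersion. Take an $A$-point of the target, with $p$ nilpotent in $A$ and $\mathfrak M$ free. Its fibre is the closed subscheme $\mathrm{Spec}\,A'$ of $Y\times_Z\mathrm{Spec}\,A$ on which the two Galois actions agree.

We must show that $A\to A'$ is surjective, and we may assume $\varpi A=0$. Let $A_1$ be the image. The matrix $\nabla$ in (4.5) is defined over $A_1$. Suppose $\Theta$ modulo $u^n$ is defined over $A_1$. By Proposition 4.3, so is each $\Theta_j$ modulo $u^n$. Then (4.5) shows that $\Theta$ modulo $u^{n+1}$ is defined over $A_1$. By induction, the universal crystal is defined over $A_1$, and so $A_1=A'$. ∎

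**Definition 7.3.** Let $\Phi$ be the composite
$$G_0^G(\overline H)\to G_0^G(\widetilde H_{\mathbb F})\to G_0^G(\widetilde Y_{\mathbb F})\cong G_0(\overline Y)\to G_0(\mathcal X_{d,\rm red}).$$
The maps are, in order: smooth pullback, tensoring with the Koszul complex of $\omega$, the homotopy isomorphism from 6.4, and proper pushforward.

## 8. Comparison with local models

Let $Y^{\mu,i}_\eta\subset Y_\eta$ be defined by the conditions of 5.4, with $(\mathfrak N,\Lambda)=(\varphi^*\mathfrak M,\mathfrak M)$. Its preimage $\widetilde Y{}^{\mu,i}_\eta$ is the zero locus of $\omega$ on the preimage $\widetilde H{}^{\mu,i}_\eta$ of $H^{\mu,i}_\eta$.

**Lemma 8.1.** *The map $Y\to\mathcal X_d$ induces an isomorphism $Y_\eta^{\mu,0}\cong\mathcal X^\mu_{d,\eta}$. It identifies the filtered bundle $\varphi^*\mathfrak M/E_\kappa$ with $D_\kappa$.*

*Proof.* By properness, it suffices to consider points over a finite local $L$-algebra $R$. Prismatic $F$-crystals over $\mathcal O_K$ are equivalent to lattices in crystalline representations, and their values on $\mathfrak S$ are Kisin's modules [BS, Theorem 5.6 and §7]. The filtration of Lemma 4.7 is the Hodge filtration [K1]. So we obtain a fully faithful functor $Y^{\mu,0}_\eta(R)\to\mathcal X^\mu_{d,\eta}(R)$.

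For essential surjectivity, take a crystalline lattice over an order of $R$. Let $\mathcal O'$ be the ring of integers of the residue field of $R$. After inverting $p$, the Kisin module is free over $\mathfrak S\otimes R$ [K2, 1.6.1]. Choose a basis lifting a basis of the Kisin module over $\mathcal O'$. The preimage of $\mathcal O'$ in $R$ is the union of the orders of $R$. So, over a large enough order, this basis spans an object of $Y$ which induces the given lattice. ∎

The lemma provides coherent models for the bundle on $\mathcal X^\mu_{d,\eta}$ attached to an irreducible $\mathcal V\in\mathcal K$. Write $\langle\mathcal V\rangle\in G_0(\mathcal X_{d,\rm red})$ for its specialisation, extended linearly to $\mathcal K$. Thus $\langle\mu,\nu\rangle=\langle\mathcal V(\mu,\nu)\rangle$.

**Proposition 8.2.** *We have $\Phi(\mathbf c(\mathcal V))=\langle\mathcal V\rangle$.*

*Proof.* The space $\widetilde H{}^{\mu,0}_\eta$ is smooth of dimension $n_0+\dim B+\dim\mathrm{Fl}_\mu$. By Lemma 8.1 and 2.2, the zero locus of $\omega$ on it has codimension $\dim B$. So the Koszul complex resolves the structure sheaf of $\widetilde Y{}_\eta^{\mu,0}$. The result follows from 3.2 and Lemma 8.1. ∎

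**Proposition 8.3.** *For elementary $s$, there is $\mathcal V'\in\mathcal K$, independent of $h$, with*
$$\Phi(\mathbf c(\mathcal V,s))=\langle\mathcal V'\rangle\qquad\text{and}\qquad\mathrm{ch}(\mathcal V')=s\,\mathrm{ch}(\mathcal V).$$

*Proof.* Let $\mathrm{Fl}_{\mu,i}$ classify a point of $\mathrm{Fl}_\mu$ together with subspaces $S^n\subset\mathrm{gr}_\kappa^n$ of total dimension $i$. Put $S_0=\bigoplus S^n$ and $Q_0=\bigoplus\mathrm{gr}_\kappa^n/S^n$. There are $\widetilde G$-equivariant maps
$$\mathrm{Fl}_\mu\xleftarrow{\ \mathrm{pr}\ }\mathrm{Fl}_{\mu,i}\xrightarrow{\ \mathrm{pr}'\ }\bigsqcup_{\mu'}\mathrm{Fl}_{\mu'},$$
where $\mathrm{pr}'$ replaces $\mathrm{Fil}_\kappa^{n+1}$ by the preimage of $S^n$ in $\mathrm{Fil}^n_\kappa$. Both are proper, and both are smooth by homogeneity. The relative tangent bundle of $\mathrm{pr}$ is
$$\mathcal T=\bigoplus_n\mathrm{Hom}(S^n,\mathrm{gr}_\kappa^n/S^n).$$

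*Step 1: the zero locus.* We claim that $Y_\eta^{\mu,i}$ is the bundle over $\bigsqcup\mathcal X^{\mu'}_{d,\eta}$ associated with $\mathrm{pr}'$.

Take $\mathfrak M'\in Y^{\mu',0}_\eta$ and a point of $\mathrm{Fl}_{\mu,i}$ above its Hodge filtration. Lemma 4.7 gives a stable lattice $\mathfrak M$ with $E_\kappa\mathfrak M'\subset\mathfrak M\subset\mathfrak M'$. It extends integrally over the flat closure of this bundle in the Grassmannian of $\mathfrak M'/E_\kappa$. It lies in $Y^{\mu,i}_\eta$, and has the same image in $\mathcal X_d$ as $\mathfrak M'$. This defines a proper map from the bundle to $Y^{\mu,i}_\eta$.

To invert it on $R$-points, take $\mathfrak M\in Y_\eta^{\mu,i}(R)$. The crystal $M=\mathfrak M/E_\kappa$ is split after inverting $p$, by Lemma 4.7. So $S=\varphi^*S_0$ for a unique graded $S_0$, by Lemma 4.8. Define $E_\kappa\mathfrak M'$ to be the preimage of $S_0$ in $\mathfrak M$, enlarging the order if necessary. Then $\varphi^*\mathfrak M'=\mathfrak M'$ away from $E$, and the Hodge filtration of $\mathfrak M'$ is given by $\mathrm{pr}'$. The claim follows from 3.1.

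*Step 2: the excess bundle.* By Step 1, $\widetilde Y{}_\eta^{\mu,i}$ is smooth of dimension $n_0+\dim\mathrm{Fl}_{\mu,i}$. By Lemma 5.5, $\widetilde H{}_\eta^{\mu,i}$ is smooth along it, of dimension $n_0+\dim B+\dim\mathrm{Fl}_\mu$. So $\mathcal E=\mathrm{coker}(d\omega)$ is a vector bundle of the same rank as $\mathcal T$, and the Koszul homology sheaves of $\omega$ are the $\wedge^n\mathcal E^\vee$. We claim that $\mathcal E\cong\mathcal T$ equivariantly.

A tangent vector to $B$ gives a first order deformation of $N=\varphi^*M$. This defines equivariant maps
$$TB\to\mathrm{Ext}^1(N,N)\to\mathrm{Ext}^1(S,Q)\cong\mathrm{Ext}^1(S_0,Q_0)=\mathcal T.$$
By Proposition 4.3(2), the Ext sheaves commute with base change and both arrows are surjective. The isomorphism can therefore be checked at points, where it is Lemma 4.8(2).

The composite kills the image of $d\omega$. Indeed, along a tangent vector to $\widetilde H{}^{\mu,i}_\eta$, the class of $d\omega$ is the difference of the deformations of $N$ given by $\Xi$ and by $F(\Theta(w))$.

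- The subcrystal $S$ lifts to the first deformation, so that class vanishes in $\mathrm{Ext}^1(S,Q)$.
- The second deformation is $\varphi^*(\Lambda/E_\kappa\Lambda)$. By Lemma 4.7, $\Lambda/E_\kappa\Lambda$ remains split, so this deformation is trivial.

Thus $\mathcal E$ surjects onto $\mathcal T$, and comparing ranks proves the claim.

*Step 3: the character.* By Steps 1 and 2 and by 3.2, the first formula holds with
$$\mathcal V'=R\mathrm{pr}'_*\big(\mathrm{pr}^*\mathcal V\otimes\mathcal U(S_0,Q_0)\otimes\wedge_{-1}\mathcal T^\vee\big).$$
The fixed points of $\mathrm{Fl}_{\mu,i}$ are the pairs $(z,I)$ with $|I|=i$. The monomial attached to $\mathrm{pr}'(z,I)$ is $x^{\xi(z)}\prod_{j\in I}x_{\kappa|_k,j}$. In the localisation formula, $\wedge_{-1}\mathcal T^\vee$ cancels the denominator coming from the fibres of $\mathrm{pr}$. What remains is $s\,\mathrm{ch}(\mathcal V)$. ∎

## 9. Main result

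**Lemma 9.1.** *The ring $\mathcal S$ is generated by the elementary elements and the inverses of the $\prod_jx_{\kappa_0,j}$.*

*Proof.* We may work with one $\kappa_0$. The ring is spanned by the orbit sums of the elements $x^\xi f(y)$, where $\xi$ is dominant and $f$ is invariant under the stabiliser of $\xi$. Under multiplication, the leading terms of these sums for the dominance order multiply.

Write $\xi$ in terms of fundamental weights. Products of elementary elements then give every leading coefficient $f$ in the subring generated by the characters of $\mathrm{GL}_d$ and of those $\mathrm{GL}_i\times\mathrm{GL}_{d-i}$ with $\xi_i>\xi_{i+1}$. This subring contains all invariants of the stabiliser. Indeed, the polynomial $\prod(t-y_j)$ of each block of $\xi$ is a quotient of the monic polynomials of two initial segments. Induction on the dominance order finishes the proof. ∎

*Proof of Theorem 1.2.* By Lemma 9.1, the ideal generated by all $\mathrm{Fr}(s)-s$ is generated by those with $s$ elementary. By (2.4), it suffices to show that $\langle\mathcal V\rangle=0$ whenever
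$$\mathrm{ch}(\mathcal V)=\sum_l(\mathrm{Fr}(s_l)-s_l)\,\mathrm{ch}(\mathcal V_l),$$
with $\mathcal V,\mathcal V_l\in\mathcal K$ and $s_l$ elementary. Let $\mathcal V_l'$ be as in Proposition 8.3, and choose $h$ large enough for the finitely many Hodge types involved. By Proposition 5.7, the class
$$\mathbf c(\mathcal V)-\sum_l\big(\mathbf c(\mathcal V_l,s_l)-\mathbf c(\mathcal V'_l)\big)$$
is killed by $\mathrm{loc}$. It is zero by Proposition 5.3. Its image under $\Phi$ is $\langle\mathcal V\rangle$, by Propositions 8.2 and 8.3. ∎

*Proof of Theorem 1.3.* Let $\mathcal S_x\subset\mathcal S$ be the subring of polynomials in $x$ alone. Restricting algebraic representations gives a surjection
$$\mathcal S_x/(\mathrm{Fr}(s)-s:s\in\mathcal S_x)\to G_0(\mathbb F[\mathrm{GL}_d(k)]).$$
The target is free of rank $q^{d-1}(q-1)$, where $q=|k|$.

The source is the ring of symmetric Laurent polynomials in $d$ variables, modulo the relations $s(x^q)=s(x)$. Let $\sigma_i$ be the elementary symmetric polynomials. In the source, $\sigma_d^{q-1}=1$, and for $i<d$ the power $\sigma_i^q$ equals $\sigma_i$ plus terms lower than $\sigma_i^q$ in the dominance order. So the source is spanned by the monomials $\prod\sigma_i^{n_i}$ with $0\le n_i<q$ for $i<d$ and $0\le n_d<q-1$. There are $q^{d-1}(q-1)$ of these, so the surjection is bijective.

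By Weyl's formula, the element of $\mathcal A$ defining $\langle\mu\rangle_J$ is $\chi_\mu a_0$. Here $\chi_\mu\in\mathcal S_x$ is the character of $\bigotimes_{\kappa\in J}H^0(\mu_\kappa-\rho)$, and $a_0\in\mathcal A$ is independent of the weights on $J$. Lift each $\lambda$ to $s_\lambda\in\mathcal S_x$, and let $\mathcal C_\lambda$ be the image of $s_\lambda a_0$ under Theorem 1.2. This gives the identity.

If $J$ contains every embedding, then $\overline{\mathcal X}{}^\mu_d$ has the dimension of $\mathcal X_{d,\rm red}$. Taking lengths at the generic points and using 3.2 gives (1.1). ∎

## 10. Small irregular weights

*Proof of Theorem 1.4.* If $e=1$, then $\mu=\widetilde\lambda$. If $J$ contains every embedding, Theorem 1.3 applies. We exclude these two cases.

Let $j=j_{\kappa_0}$ be the number of elements of $J$ above $\kappa_0$. Put $(c_{\kappa_0},r_{\kappa_0})=(e-j,\,p+j-1)$ if $j>0$, and $(0,0)$ if $j=0$. On $H_\eta^{\mu,0}$ we have $\theta\Lambda\subset\prod_{\kappa\notin J}E_\kappa\cdot\Lambda$. This inclusion and the bound on $\mu$ show that the special fibre of its flat closure is supported on $\overline H{}^{c,r}$. The same holds for each $\widetilde\lambda$.

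By Weyl's formula and Proposition 5.3, the required identity between the classes $\mathbf c(\mathcal V)$ holds in $G_0^G(\overline H{}^{c,r})$. Let $\overline Y{}^{c,r}\subset\overline Y$ be the corresponding closed locus. Applying $\Phi$ with supports gives $\langle\mu\rangle_J=\sum m_\lambda\langle\widetilde\lambda\rangle_J$ in $G_0$ of the image of $\overline Y{}^{c,r}$. To pass to cycles, it remains to show
$$\dim\overline Y{}^{c,r}\le|J|\,d(d-1)/2.$$

First, $\overline Y{}^{c,r}\to\overline Z$ is injective on points. Suppose two compatible crystal structures agree modulo $u^n$ in the factor $\kappa_0\circ\varphi$. By Lemma 4.6, they agree modulo $u^{pn+e+p-1-r_{\kappa_0}}$ in the factor $\kappa_0$. We have $r_{\kappa_0}\le e+p-1$, with strict inequality at least once. Iterating shows that the structures are equal.

By 6.4, it now suffices to bound the image in each factor of $\overline{\mathrm{Gr}}$ by $j\,d(d-1)/2$. This is clear if $j=0$, so assume $j>0$. Lemma 4.6 gives $\Xi\equiv0$ modulo $u^{e+p-1}$. On the trivial crystal,
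$$\theta(u^l)=\sum_n\binom ln u^{l+n(e-1)}\theta(X^n).$$
Here $\theta(X^n)$ is zero for $1<n<p$, and is divisible by $u^e$ for $n\ge p$. Since $e\geq2$, it follows that $\theta\equiv u^e\,d/du$ on $u^l\mathfrak N$, modulo $u^{l+e+p-1}\mathfrak N$. For some $l$ we have $u^{l+p+j-1}\mathfrak N\subset\Lambda\subset u^l\mathfrak N$. The condition $\theta\Lambda\subset u^{e-j}\Lambda$ therefore implies that $u^j\,d/du$ preserves $\Lambda$.

We count these lattices as in [B1, §7]. Each Schubert cell is covered by permutation translates of a chart $\{n\Lambda_\xi\}$, where $n$ is unipotent triangular and $\deg n_{ab}<l_{ab}:=|\xi_a-\xi_b|$. The condition becomes $u^jn^{-1}\,dn/du\in\mathrm{End}(\Lambda_\xi)$. It determines $dn_{ab}/du$ modulo $u^{l_{ab}-j}$ from the entries nearer the diagonal. Since $l_{ab}-j\le p-1$, at most $j$ coefficients of each $n_{ab}$ remain free. ∎

## 11. An example

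*Proof of Proposition 1.5.* Take $\pi=p$ and $q=p^2$, and label Hodge types by $\mu_\kappa$. Multiply the relation $x_1^q+x_2^q=x_1+x_2$ by $(x_1^p-x_2^p)/(x_1-x_2)$. Cycles as in the proposition would then give
$$[\overline{\mathcal X}{}_2^{(q+p,0)}]=[\overline{\mathcal X}{}_2^{(q,p)}]+[\overline{\mathcal X}{}_2^{(p+1,0)}]+[\overline{\mathcal X}{}_2^{(p,1)}].$$
We find a representation in the support of the left side only. We enlarge $\mathcal O$ freely.

For these types, a Breuil–Kisin module amounts to an $\mathcal O[[u]]$-module with an operator $\phi=\varphi^2$, semilinear for $u\mapsto u^q$. Let $r\in\{p+1,q+p\}$, and take a module of type $(r,0)$ on which $\phi$ is not nilpotent modulo $\mathfrak m$. By Hensel's lemma it has an étale submodule of rank one with free quotient. Up to unramified twist, it is therefore given by
$$\phi(e_1)=\alpha e_1,\qquad\phi(e_2)=(u-p)^re_2+ae_1,\qquad\alpha\in\mathcal O^\times.$$
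Successively changing $e_2$ by multiples of $e_1$ makes $a$ a polynomial of degree $<r$. This process converges, because $qn\ge r$ implies $qn-r>n$. Put $a_*=1$ if $r=p+1$, and $a_*=1+(r/p)u^q$ if $r=q+p$.

**Claim.** *If this module is crystalline, then $a\equiv a(0)a_*$ modulo $\varpi$.*

Put $\ell=\prod_{n\ge0}(1-u^{q^n}/p)^r$. Over the open unit disc, the $\phi$-eigenvectors are $e_1$ and $\ell e_2+fe_1$, where
$$(-p)^rf-\alpha\phi(f)=\phi(\ell)a.$$
By [K1, §1.2], a nonzero constant combination of them, spanning $\mathrm{Fil}^r$, is divisible by $(u-p)^r$. So $f$ is constant modulo $(u-p)^r$.

Let $w$ be the Gauss valuation with $w(u)=w(p)=1$. Taking remainders modulo $(u-p)^r$ does not decrease $w$. We have $w(\phi(\ell)a_*-1)\ge t$, where $t=q-1$ for $r=p+1$ and $t=2q-2$ for $r=q+p$.

Write $a=a(0)a_*+b$, and let $b_1$ be the coefficient of $u$ in $b$. Solving for $f$ gives
$$(-p)^r(f-f(0))=\sum_{n\ge0}\big(\alpha(-p)^{-r}\big)^n\phi^n\big(\phi(\ell)a-a(0)\big)=b+\alpha(-p)^{-r}b_1u^q+\mathrm{Err}.$$
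Since $\phi^n$ raises the valuation of $u^l$ by $l(q^n-1)$, we have
$$w(\mathrm{Err})\ge t':=\min\{t,\ w(b)+q-p-2\}.$$

If $r=p+1$, the middle term also has valuation at least $t'$, so $w(b)\ge t'$. If $r=q+p$, the sum of the first two terms is a polynomial of degree $<r$ with no constant term, so it has valuation at least $t'$. Its linear term then bounds $b_1$, and we get $w(b)\ge t'-p-1$.

For $p\ge5$ we have $q-p-2>p+1$. In both cases it follows that $w(b)\ge t-p-1>r-1$. So $b\equiv0$ modulo $\varpi$, which proves the claim.

Now take $r=q+p$. The ratio of the two residual characters is nontrivial on inertia. Choose $\alpha$ so that it is not cyclotomic. The space of crystalline extensions has dimension one, so there is a crystalline lattice whose reduction $\overline\rho$ is a nonsplit extension. By [GLS, Lemma 5.4.2], $\overline\rho$ remains nonsplit over $K(\pi^{1/p^\infty})$. By the claim we may assume $\overline a=1+u^q$. With $e_2'=u^{-1}e_2$, the étale $\phi$-module of $\overline\rho$ is
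$$\phi(e_1)=\alpha e_1,\qquad\phi(e_2')=u^{p+1}e_2'+(1+u^{-q})e_1.$$

Suppose $\overline\rho$ has a lift of one of the other three types $(r_1,r_2)$. This gives a lattice with basis $u^{k_1}e_1,\ u^{k_2}e_2'+ze_1$, where
$$r_2\le k_1(q-1)\le r_1,\qquad(k_1+k_2)(q-1)+p+1=r_1+r_2.$$
These conditions exclude $(p,1)$. For $(q,p)$ they force $(k_1,k_2)=(1,0)$, and for $(p+1,0)$ they force $(k_1,k_2)=(0,0)$. In both cases
$$\phi(e_2'+ze_1)=u^{p+1}(e_2'+ze_1)+a'e_1,\qquad a'=1+u^{-q}+\alpha\phi(z)-u^{p+1}z.$$

For type $(q,p)$, the series $a'$ is divisible by $u^{p+1}$. For type $(p+1,0)$, the claim lets us choose $z$ so that $a'$ is constant. However, $a'$ is integral only if $z\in-\alpha^{-1}u^{-1}+\mathbb F[[u]]$. The coefficient of $u^p$ in $a'$ is then $\alpha^{-1}\ne0$, which contradicts both cases. ∎
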